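\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathrm N}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\II}{\mathcal I}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\operatorname{li}}
\newcommand{\ec}{\check e}
\newcommand{\bg}{\mathbf g}
\newcommand{\bn}{\mathbf n}

\title{The bias between Kummer's three classes of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kummer divided the primes $p\equiv1\pmod3$ into three classes according to the position of the cubic Gauss sum. He found the first class the largest and the third the smallest. Each class is known to have density $1/3$. We prove unconditionally that Kummer's ordering nevertheless holds for all large cutoffs $X$. The three counts differ from their mean by $\kappa\li(X^{5/6})$, $0$ and $-\kappa\li(X^{5/6})$, with an explicit $\kappa>0$ and an error $O(X^{5/6-1/500})$. Earlier asymptotics on this scale required a smooth function of the angle, even under the Generalized Riemann Hypothesis. The proof uses a Gram formula for cubic and sextic Gauss sums that is uniform in the level and in the angular frequency, a centered comparison of scales, and amplification by sixth powers.
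\end{abstract}

\section{Introduction}

An equidistribution theorem gives each arc of the circle its share of the primes. It does not say which of two equal arcs is ahead. For cubic Gauss sums that question goes back to Kummer's computations of 1846. This paper answers it for the three sets of angles that he considered.

For a prime $p\equiv1\pmod3$ let
\[
 S_p=\sum_{x\bmod p}\exp(2\pi ix^3/p).
\]
This real number is a root of an explicit cubic polynomial, which has one root in each of the intervals
\[
 (\sqrt p,2\sqrt p),\qquad(-\sqrt p,\sqrt p),\qquad(-2\sqrt p,-\sqrt p).
\]
The prime $p$ belongs to class $1$, $2$ or $3$ according to the interval containing $S_p$. Let $\KK_j(X)$ count the primes $p\le X$ of class $j$. Kummer \cite{Kum} found the counts $24,14,7$ at $X=500$ and suggested the ratio $3:2:1$. Von Neumann and Goldstine \cite{NG} found $272,201,138$ at $X=10^4$. Heath-Brown and Patterson \cite{HBP} proved that the limiting ratio is $1:1:1$.

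\subsection{The main results}

Our first result gives the second term in each count.

\begin{theorem}\label{thm:kummer}
For $j=1,2,3$ and $X\ge3$,
\[
 \KK_j(X)=\frac{\pi(X;3,1)}3+(2-j)\,\kappa\li(X^{5/6})+O(X^{5/6-1/500}),
\]
where
\[
 \kappa=\frac1{\sqrt3\,(2\pi)^{1/3}\,\Gamma(2/3)}=0.231\ldots.
\]
In particular, $\KK_1(X)>\KK_2(X)>\KK_3(X)$ for all sufficiently large $X$.
\end{theorem}

Thus the lead changes only finitely often, in contrast with Chebyshev's race modulo $4$. The same ordering holds for the primes in $(X,X+X^{500/501}]$ when $X$ is large.

For the second result, let $\OO=\mathbb Z[\omega]$ with $\omega=e^{2\pi i/3}$, and put $\N z=|z|^2$ and $\ec(z)=\exp(2\pi i(z+\bar z))$. An element $c\equiv1\pmod3$ is called primary. For such $c$ define
\[
 g(c)=\frac1{|c|}\sum_{d\bmod c}\Big(\frac dc\Big)_3\ec\Big(\frac dc\Big),
 \qquad c_*=\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.
\]
At a primary prime $\varpi$ write $g(\varpi)=e^{i\theta_\varpi}$. If $\N\varpi=p$, then $S_p=2\sqrt p\cos\theta_\varpi$.

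\begin{theorem}\label{thm:bv}
Let $h$ be a function of bounded variation on $\mathbb R/2\pi\mathbb Z$ with
\begin{equation}\label{eq:three}
 h(\theta)+h(\theta+2\pi/3)+h(\theta+4\pi/3)=0\qquad\text{for all }\theta .
\end{equation}
Put $\|h\|=\sup|h|+\operatorname{Var}h$. Then, for $X\ge3$ and with an absolute implied constant,
\[
 \sum_{\N\varpi\le X}h(\theta_\varpi)
 =\frac{c_*}\pi\li(X^{5/6})\int_0^{2\pi}h(\theta)\cos\theta\,d\theta
  +O\big(\|h\|X^{5/6-1/500}\big).
\]
\end{theorem}

Condition \eqref{eq:three} removes the Fourier modes divisible by three. Those modes are Hecke characters, and the nonconstant ones have prime sums whose size on this scale depends on zeros with real part near or beyond $5/6$. Each of Kummer's classes meets every orbit of rotation by $2\pi/3$ once. Its indicator function, less $1/3$, therefore satisfies \eqref{eq:three}.

The main term is the one obtained by formally summing Patterson's conjectures \cite{P2} over the Fourier series of $h$. Heath-Brown \cite{HB} proved the bound $O(X^{5/6+\eps})$ for $h=\cos$. The two earlier asymptotic results are due to Dunn and Radziwi\l\l\ \cite{DR} and to OpenAI \cite{O1}:
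\[
\begin{array}{c|c|c|c}
 &\text{function of the angle}&\text{cutoff in the norm}&\text{hypothesis}\\ \hline
 \text{\cite{DR}}&\text{smooth; modes }|k|\le X^{1/100}&\text{smooth}&\text{GRH}\\
 \text{\cite{O1}}&\text{one fixed mode, }3\nmid k&\text{sharp}&\text{none}\\
 \text{Theorem \ref{thm:bv}}&\text{bounded variation, \eqref{eq:three}}&\text{sharp}&\text{none}
\end{array}
\]
Both earlier results are stated with error $o(X^{5/6}/\log X)$. Neither determines the class counts to this accuracy, since smoothing a jump at negligible cost introduces modes up to about $X^{1/6}$.

\subsection{Two divisor ranges and their common estimate}

Since $g(\varpi)^3=-\varpi/|\varpi|$, Theorem \ref{thm:bv} amounts to summing $g(\varpi)$ over an arbitrary sector. We write $\Lambda(c)=-\sum_{ab=c}\mu(a)\log\N a$ and divide the sum slightly below $\N a=X^{2/3}$.

In the lower range the sum over $b$ is a sum of cubic Gauss sums. Its mean square has a main term of rank one. We cancel that term by subtracting two scales, and then telescope. This centered comparison is due to Xu and Sang \cite[Section 5.1]{XS}, and is related to the corrected dispersion of \cite{DR}. For mean squares of Kubota's series by the Rankin--Selberg method, see de Faveri, Dunn and Hoffstein \cite{DDH}.

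In the upper range we use the fact that $\mu(c)g(c)$ is essentially a sextic Gauss sum. The sum over $a$ becomes a sextic sum of level $b$. Its individual bound is exactly of the critical size at $\N b=X^{1/3}$, and amplification by sixth powers improves it. The absorption of $\mu$ into Gauss sums and the use of sixth powers are taken from OpenAI's work on zero-free half-planes \cite{O2}. The frequencies that remain are confined to thin layers around the boundary of the sector. There we save on the diagonal of a bilinear form, as is done for the radial cutoff in \cite{O1}.

Both ranges depend on one mean square, Proposition \ref{prop:gram}. It comes from the classical inner product formula for incomplete Eisenstein series, applied with Kubota's multiplier \cite{Kub}; compare \cite{Iw}. The essential feature is the factor $T^2+M/R$. In it the frequency $T$ and the length $M$ of the average enter additively.

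\subsection{Analytic inputs}

Besides standard prime counting and classical facts about residue symbols and Gauss sums, we quote only Patterson's residue, stated as Proposition \ref{prop:residue}. It identifies the constant. We use no large sieve inequality and no zero-free half-plane.

\paragraph{Organization.}
Section \ref{sec:setup} fixes the notation, and Section \ref{sec:gram} proves the Gram estimate. Sections \ref{sec:cubic} and \ref{sec:sextic} treat the two divisor ranges. Section \ref{sec:layers} bounds the boundary layers. The theorems are proved in Section \ref{sec:proof}.

\section{Common framework and analytic inputs}\label{sec:setup}

\subsection{Symbols and Gauss sums}

Call an element of $\OO$ \emph{admissible} if it is primary and prime to $2$. Unless stated otherwise, sums over $a,b,c,r,t$ and over their divisors are restricted to admissible elements, and $p$ now denotes an admissible prime. Put $\chi_c(x)=(x/c)_6$. This is zero when $(x,c)\ne1$, and $\chi_1$ is identically one.

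Every element congruent to $1$ modulo $72$ is a sixth power in the completions at $2$ and at $\sqrt{-3}$. Hilbert reciprocity \cite[VI.8]{Neu} therefore gives the following rules for admissible $c,c'$.
\begin{description}
\item[(R1)] If $x\ne0$ is prime to $cc'$, and $c\equiv c'$ modulo $72$ and modulo each admissible prime dividing $x$, then $\chi_c(x)=\chi_{c'}(x)$.
\item[(R2)] If $(c,c')=1$, then $\chi_c(c')/\chi_{c'}(c)$ depends only on $c$ and $c'$ modulo $72$. It equals one if $c\equiv1\pmod{72}$.
\end{description}

For $m\in\OO$ define
\[
 G_j(m,c)=\frac1{|c|}\sum_{d\bmod c}\chi_c(d)^j\,\ec(md/c),
 \qquad\text{so that } g(c)=G_2(1,c).
\]
For $(m,c)=1$ and $(a,b)=1$ one has
\begin{equation}\label{eq:crt}
 G_j(m,c)=\overline{\chi_c(m)}^jG_j(1,c),\qquad
 G_j(m',ab)=\chi_a(b)^j\chi_b(a)^jG_j(m',a)G_j(m',b)
\end{equation}
for every $m'$. Also $|G_j(1,c)|=\mu^2(c)$ for $1\le j\le5$. Evaluation at prime powers shows that $|G_j(m,c)|\le\N(m,c)^{1/2}$, where $(m,c)$ is the greatest common divisor. It also shows that, for $k\ge1$,
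\begin{equation}\label{eq:local}
 G_j(m,p^k)=0\quad\text{unless}\quad k=v_p(m)+1,\quad\text{or}\quad k\le v_p(m)\text{ and }6\mid jk .
\end{equation}
Finally, for all $a,b,c$,
\begin{equation}\label{eq:cubic}
 g(c)^3=\mu(c)\frac c{|c|},\qquad g(ab)=g(a)g(b)\overline{\chi_b(a)}^2;
\end{equation}
see \cite[Section 2]{DR}.

\begin{lemma}\label{lem:mobius}
There is a function $\nu$ of modulus one, depending only on $c$ modulo $72$, such that
\[
 \mu(c)g(c)=\nu(c)\frac c{|c|}\overline{G_1(1,c)}.
\]
\end{lemma}

\begin{proof}
Both sides vanish unless $c$ is squarefree. Write $G_j=G_j(1,c)$. For prime $c$, the Davenport--Hasse product formula \cite[Chapter 11]{BEW} reads $G_1G_4=\overline{\chi_c(4)}G_2G_3$. Since $G_4=\overline{G_2}$, this says that
\[
 G_1=\overline{\chi_c(4)}\,G_2^2G_3 .
\]
The identity extends to squarefree $c$ by \eqref{eq:crt}, because $2\cdot2+3\equiv1\pmod6$. Multiply it by $G_2$ and use \eqref{eq:cubic}. This gives the lemma with $\nu(c)=\overline{\chi_c(4)}G_3$.

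The first factor has period $72$ by (R1). The second is $|c|^{-1}\sum_{x\bmod c}\ec(x^2/c)$. By Hecke's reciprocity law for quadratic Gauss sums \cite[\S57]{He}, it depends only on $c$ modulo $12$. There is no archimedean factor, since the field has no real place.
\end{proof}

\subsection{Profiles and Patterson's residue}

The unitary characters of $\CC^\times$ are $\xi(z)=|z|^{i\tau}(z/|z|)^\ell$. Put $T=1+|\tau|+|\ell|$. A \emph{profile of frequency $T$} is a function $f=\xi W$, where $W$ is smooth, is supported in a fixed annulus about zero, and has each derivative $O(1)$. Implied constants may depend on the annulus and on finitely many of these bounds, but never on $\xi$. With $dz$ denoting Lebesgue measure, put
\[
 \II(f)=\frac1\pi\int_\CC f(z)(\N z)^{-1/6}\,dz,\qquad
 \widehat f(w)=\int_\CC f(z)\ec(-wz)\,dz .
\]
We call $f$ \emph{centered} if $\II(f)=0$.

\begin{proposition}[Patterson's residue]\label{prop:residue}
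For fixed squarefree primary $r$ and fixed $V\in C_c^\infty((0,\infty))$,
\[
 \sum_{\substack{c\ {\rm primary}\\ r\mid c}}
 \big(g(c)-c_*\mu^2(c)(\N c)^{-1/6}\big)V(\N c/X)=o(X^{5/6}).
\]
Here $r$ and $c$ may be even.
\end{proposition}

This is a consequence of Patterson's evaluation of the cubic theta function \cite{P1}. It follows from the unconditional formula \cite[Proposition 5.3]{DR} after removing cubes. In the form above it is the bounded-level case of the Type I comparison in \cite[Section 3]{O1}.

Let $\zeta^*$ be the Dedekind zeta function of $\mathbb Q(\omega)$ without its factors above $6$, and put
\[
 \mathfrak d=\frac{\operatorname{Res}_{s=1}\zeta^*(s)}{\zeta^*(2)},\qquad
 \rho(a)=\prod_{p\mid a}(1+\N p^{-1})^{-1}.
\]
The squarefree admissible elements prime to $a$ have density $\mathfrak d\rho(a)$ with respect to the norm. Apply the proposition with $r=a$ and with $r=-2a$, and subtract. For fixed squarefree admissible $a$ and a fixed radial profile $f$, we obtain
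\begin{equation}\label{eq:limit}
 \lim_{B\to\infty}B^{-5/6}\sum_bg(ab)f(b/\sqrt B)
 =c_*\mathfrak d\,\rho(a)(\N a)^{-1/6}\II(f).
\end{equation}

\section{A Gram estimate uniform in level and frequency}\label{sec:gram}

Fix an admissible class $c_0$ modulo $72$. For squarefree $r$ and $j\in\{1,2\}$, put
\[
 S_{j,r}(m)=\sum_{\substack{c\equiv c_0\ (72)\\ r\mid c}}G_j(m,c)f(c/\sqrt Y).
\]

\begin{proposition}\label{prop:gram}
Let $M,Y\ge1$ and $R=\N r$, and let $f$ be a profile of frequency $T$. If $j=2$, assume that $f$ is centered. Then
\[
 \sum_{\substack{m\in\OO\\ \N m\le M}}|S_{j,r}(m)|^2\ll Y\Big(T^2+\frac MR\Big)\Delta_j,
\]
where
\[
 \Delta_1=1+\frac{(Y^2/M)^{1/6}}{T^2R},\qquad\Delta_2=\log^3(2Y).
\]
\end{proposition}

We realize these sums as Fourier coefficients of a function on $\mathrm{SL}_2(\CC)$. The norm of that function on an arithmetic quotient can be computed exactly.

\subsection{The multiplier}

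Let $\VV_r$ be the set of coprime row vectors $v=(c,d)\in\OO^2$ with $v\equiv(c_0,0)\pmod{72}$ and $r\mid c$. Put $\chi(v)=\chi_c(d)$. Let $\Gamma_r$ be the group of matrices
\[
 \gamma=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{pmatrix}\in\mathrm{SL}_2(\OO),
 \qquad\gamma\equiv I\pmod{72},\quad r\mid\mathsf c .
\]
It acts on $\VV_r$ on the right. We also write
\[
 \bn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
 \bar\bn(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
 \mathbf a(s)=\begin{pmatrix}e^s&0\\0&e^{-s}\end{pmatrix}.
\]

The action is transitive. Indeed, complete $v,v'\in\VV_r$ to bases $(v,w)$ and $(v',w')$ of determinant one. After adding a multiple of $v'$ to $w'$, we may assume $w'\equiv w\pmod{72}$. The matrix taking the first basis to the second lies in $\Gamma_1$. It lies in $\Gamma_r$ because $r$ divides both $c$ and $c'=c\mathsf a+d\mathsf c$. By the same argument, the stabilizer of $v$ consists of the maps $w\mapsto w+yv$ with $y\in72\OO$.

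The first assertion below is a form of Kubota's theorem \cite{Kub}.

\begin{lemma}\label{lem:mult}
\textup{(i)} For $v\in\VV_1$ and $\gamma\in\Gamma_1$, one has $\chi(v\gamma)=\chi(v)\chi_{\mathsf a}(\mathsf b)$.

\textup{(ii)} Let $v\in\VV_r$, let $w\in\OO^2$ satisfy $\det(v,w)=1$, and let $v'=xv+Dw$ with $x,D\in\OO$. Then $v'\in\VV_r$ if and only if
\[
 72r\mid D,\qquad x\equiv1\pmod{72},\qquad(x,D)=1 .
\]
In that case, if $D\ne0$, then $\chi(v')=\epsilon\chi(v)\chi_x(D)$, where the root of unity $\epsilon$ depends only on $c_0$.
\end{lemma}

\begin{proof}
(i) If $d=0$, then $c=1$ and there is nothing to prove. Assume $d\ne0$. By (R1), replacing $\gamma$ by $\gamma\bar\bn(y)$ with $72\mid y$ changes neither side. We may thus assume $(\mathsf a,d)=1$.

Write $v\gamma=(c',d')$. Then $c'=c\mathsf a+d\mathsf c$ is prime to $\mathsf ad$, and $\mathsf ad'\equiv d\pmod{c'}$. Rules (R1) and (R2) give
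\[
 \chi_{c'}(d)=\chi_c(d)\chi_{\mathsf a}(d),\qquad
 \chi_{c'}(\mathsf a)=\chi_{\mathsf a}(c')=\chi_{\mathsf a}(d\mathsf c).
\]
Hence $\chi_{c'}(d')=\chi_c(d)\overline{\chi_{\mathsf a}(\mathsf c)}$. To finish, use $\mathsf{bc}\equiv-1\pmod{\mathsf a}$ and $\chi_{\mathsf a}(-1)=1$.

(ii) The membership conditions follow because $v,w$ is a basis and the first coordinate $w_1$ of $w$ is prime to $c$. For the formula, we may by (i) apply one matrix $\bar\bn(y)\in\Gamma_1$ to $v,w,v'$. Choose it so that $(c,D)=1$. Then $c'=xc+Dw_1$ is prime to $cD$. From $D=cd'-dc'$ and (R1),
\[
 \chi_{c'}(D)=\chi_{c'}(c)\chi(v'),\qquad
 \chi_c(D)=\chi_c(-c')\chi(v),\qquad
 \chi_{c'}(D)=\chi_x(D)\chi_c(D).
\]
This proves the formula with $\epsilon=\chi_c(-c')\overline{\chi_{c'}(c)}$. By (R1) and (R2), this number depends only on $c_0$.
\end{proof}

\subsection{The inner product}

For $f_1\in C_c^\infty(\CC^\times)$ and $U\in C_c^\infty(\CC)$, define a function on $\CC^2$ by
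\[
 \phi(c,d)=\phi_{f_1,U}(c,d)=f_1(c/\sqrt Y)\,U(\sqrt M\,d/c).
\]
For $\bg\in\mathrm{SL}_2(\CC)$ put
\[
 E_\phi(\bg)=\sum_{v\in\VV_r}\chi(v)^j\phi(v\bg).
\]
The sum is locally finite. By Lemma \ref{lem:mult}(i), $|E_\phi|$ is left invariant under $\Gamma_r$. We use the Haar measure $du\,dy$, where a matrix has rows $u=(u_1,u_2)$ and $(0,u_1^{-1})+yu$. Let $\|E_\phi\|$ be the $L^2$ norm on $\Gamma_r\backslash\mathrm{SL}_2(\CC)$. Put $n=6/j$ and
\[
 \Phi(y)=\int U(z)\overline{U(z+y)}\,dz,\qquad
 \Psi(y)=\iint f_1(z_1)\overline{f_1(z_2)}\,\Phi\Big(\frac y{z_1z_2}\Big)dz_1dz_2 .
\]

\begin{lemma}\label{lem:inner}
With $C=\operatorname{area}(\CC/72\OO)$,
\begin{equation}\label{eq:inner}
 \|E_\phi\|^2=\frac{Y^2}M\bigg\{C\|U\|_2^2\int|zf_1(z)|^2dz
 +\bar\epsilon^{\,j}\sum_{D_0}\sum_{t\equiv0\ (r)}\frac{\varphi(t)}{\N t}
   \Psi\Big(\frac{D_0t^n\sqrt M}Y\Big)\bigg\}.
\end{equation}
Here $D_0$ runs over the nonzero multiples of $72$ in $\OO$ with no admissible prime factor.
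\end{lemma}

\begin{proof}
Expand the square and unfold over the orbits of $\Gamma_r$ on pairs $(v,v')$. By transitivity we may fix $v$, and a vector $w$ with $\det(v,w)=1$. Write $v'=xv+Dw$. If $D=0$, then $v'=v$, and the contribution is $C\int_{\CC^2}|\phi|^2$. This is the first term of \eqref{eq:inner}.

If $D\ne0$, the stabilizer of $v$ acts freely by $x\mapsto x+72kD$, $k\in\OO$. Each orbit contributes $\bar\epsilon^{\,j}\overline{\chi_x(D)}^j$ times $\int\phi(v\bg)\overline{\phi(v'\bg)}\,d\bg$. Write
\[
 v\bg=c_1(1,z),\qquad w\bg=(0,c_1^{-1})+y\,v\bg,\qquad c_2=(x+Dy)c_1 .
\]
Then $v'\bg=c_2\big(1,z+D/(c_1c_2)\big)$ and $d\bg=(\N D)^{-1}dc_1\,dc_2\,dz$. The integral is therefore
\[
 \frac1{\N D}\,\frac{Y^2}M\,\Psi(D\sqrt M/Y).
\]

It remains to sum over $x$ modulo $72D$. Write $D=D_0D_1$ with $D_1$ admissible. Rules (R1) and (R2) give $\chi_x(D)=\chi_{D_1}(x)$. The sum over $x$ vanishes unless $D_1=t^n$, and then it has $\N D\,\varphi(t)/\N t$ equal terms. Finally, $r\mid D$ if and only if $r\mid t$.
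\end{proof}

\subsection{The power frequencies}

\begin{lemma}\label{lem:norm}
Let $f_1$ be a profile of frequency $T$. Let $U$ have bounded support and each derivative $O(1)$. If $j=2$, assume that
\begin{equation}\label{eq:center}
 \int f_1(z)(\N z)^{1/3}dz=0 .
\end{equation}
Then $\|E_\phi\|^2\ll Y^2\Delta_j/M$.
\end{lemma}

\begin{proof}
The function $\Psi$ has bounded support. Each of its derivatives is $O(1)$ independently of $T$, since derivatives fall only on $\Phi$. Writing $f_1=\xi W$, we have
\[
 \Psi(y)=\int\Phi(y/w)\,\overline{\xi(w)}
 \bigg(\int\xi(z)^2W(z)\overline{W(w/z)}\,\frac{dz}{\N z}\bigg)dw\ll T^{-2},
\]
by two integrations by parts in the inner integral. For $j=1$, each $D_0$ admits $O\big((Y^2/M)^{1/6}(\N D_0)^{-1/6}R^{-1}\big)$ values of $t$. The sum over $D_0$ converges, which proves this case.

For $j=2$, put $\Theta(z)=\Psi(z^3)$. Its integral is a form of rank one in $f_1$:
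\[
 \int\Theta(z)\,dz=\frac13\int\Psi(y)\frac{dy}{(\N y)^{2/3}}
 =\frac13\bigg|\int f_1(z)(\N z)^{1/3}dz\bigg|^2\int\Phi(y)\frac{dy}{(\N y)^{2/3}}=0 .
\]
The admissible elements form three cosets of $6\OO$. Poisson summation thus gives $\sum_t\Theta(ut)\ll1$ uniformly in $u\in\CC^\times$. The sum is zero unless $u\ll1$.

Insert $\varphi(t)/\N t=\sum_{k\mid t}\mu(k)/\N k$ in \eqref{eq:inner}, and write $t=\operatorname{lcm}(r,k)t'$. The sum over $t'$ is $O(1)$, and it vanishes unless $\N(D_0k^3)\ll Y^2$. There are $O(\log^2(2Y))$ choices of $D_0$. The sum over $k$ costs one more logarithm.
\end{proof}

\subsection{Restriction to a horosphere}

\begin{proof}[Proof of Proposition \ref{prop:gram}]
Take $f_1(z)=f(z)/|z|$. Then \eqref{eq:center} is the condition $\II(f)=0$. Fix a smooth bump $U$ with $|\widehat U(w)|\gg1$ for $|w|\le1$. Let $\mathcal P$ be a fundamental parallelogram for $72\OO$. Unfolding the sum over $d$ gives, for $m\in\OO$,
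\[
 \int_{\mathcal P}E_\phi(\bn(x))\,\ec(-mx)\,dx
 =\frac{\sqrt Y}M\,\widehat U(m/\sqrt M)\,S_{j,r}(m).
\]
By Bessel's inequality,
\begin{equation}\label{eq:bessel}
 \sum_{\N m\le M}|S_{j,r}(m)|^2\ll\frac{M^2}Y\int_{\mathcal P}|E_\phi(\bn(x))|^2dx .
\end{equation}

We thicken the domain of integration. Put $\varrho=\sqrt M/T$. Write $f_1=\xi W$ and $\sigma=(i\tau+\ell)/2$, so that $z\partial_z\xi=\sigma\xi$. The holomorphic derivatives in $y$ and $s$ of
\[
 E_\phi(\bg\bar\bn(y))\qquad\text{and}\qquad\overline{\xi(e^s)}\,E_\phi(\bg\mathbf a(s))
\]
are obtained by applying $d\,\partial_c$ and $c\partial_c-d\partial_d-\sigma$, respectively, to $\phi$. Direct calculation gives
\begin{align*}
 \varrho\,d\,\partial_c\,\phi_{\xi W,U}
  &=T^{-1}\big(\phi_{\xi(\sigma W+zW_z),\,zU}-\phi_{\xi W,\,z^2U_z}\big),\\
 (c\partial_c-d\partial_d-\sigma)\phi_{\xi W,U}
  &=\phi_{\xi zW_z,\,U}-2\phi_{\xi W,\,zU_z}.
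\end{align*}
The antiholomorphic derivatives are analogous. Since $\sigma\ll T$, each right side is a bounded combination of functions covered by Lemma \ref{lem:norm}. Condition \eqref{eq:center} is preserved: write $\xi zW_z=z\partial_zf_1-\sigma f_1$ and integrate by parts.

Apply the planar Sobolev inequality first on the disc $|y|\le\varrho$, and then on $|s|\le1$. We obtain $O(1)$ functions $\phi'$ covered by Lemma \ref{lem:norm} such that
\begin{equation}\label{eq:sobolev}
 \int_{\mathcal P}|E_\phi(\bn(x))|^2dx\ll\varrho^{-2}\sum_{\phi'}\int_\Omega|E_{\phi'}(\bg)|^2d\bg .
\end{equation}
Here $\Omega=\{\bn(x)\bar\bn(y)\mathbf a(s):x\in\mathcal P,\ |y|\le\varrho,\ |s|\le1\}$. On this set Haar measure is comparable to $dx\,dy\,ds$.

Finally we bound the multiplicity of $\Omega$ in the quotient. Let $\bg=\bn(x)\bar\bn(y)\mathbf a(s)\in\Omega$ and $\gamma\in\Gamma_r$. The bottom row of $\gamma\bg$ is
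\[
 \big((\mathsf c+(\mathsf d+\mathsf cx)y)e^s,\ (\mathsf d+\mathsf cx)e^{-s}\big).
\]
If $\gamma\bg\in\Omega$, then $\mathsf d+\mathsf cx\ll1$ and $\mathsf c\ll\varrho$. Since $r\mid\mathsf c$, there are $O(1+\varrho^2/R)$ possible rows $(\mathsf c,\mathsf d)$. Each determines $\gamma$ up to left multiplication by $\bn(72k)$, and at most one $k$ places $\gamma\bg$ in $\Omega$.

Thus \eqref{eq:sobolev} is $O\big((\varrho^{-2}+R^{-1})Y^2\Delta_j/M\big)$. Substitution in \eqref{eq:bessel} proves the proposition.
\end{proof}

\section{Cubic sums and the centered comparison}\label{sec:cubic}

We first estimate centered profiles. A comparison of adjacent scales then recovers the main term for an arbitrary profile.

\begin{proposition}\label{prop:cubic}
For $A,B\ge1$ and a profile $f$ of frequency $T$,
\[
 \begin{split}
 \sum_{\N a\le A}\mu^2(a)\bigg|\sum_bg(ab)f(b/\sqrt B)
  &-c_*\mathfrak d\,\frac{\rho(a)}{(\N a)^{1/6}}B^{5/6}\II(f)\bigg|\\
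 &\ll_\eps(AB)^\eps\big(AB^{1/2}+(AB)^{5/8}T^{3/4}\big).
 \end{split}
\]
\end{proposition}

\begin{proof}
Suppose first that $f$ is centered. By \eqref{eq:crt} and \eqref{eq:cubic},
\[
 g(ab)=g(a)G_2(a,b)\sum_{r\mid(a,b)}\mu(r).
\]
Put $R_0=(AB)^{1/4}T^{-1/2}$. For $\N r\le R_0$, divide $b$ into classes modulo $72$. Apply Cauchy--Schwarz over the $O(A/\N r)$ multiples $a$ of $r$, followed by Proposition \ref{prop:gram} with $M=A$ and $Y=B$. These terms contribute
\[
 \ll B^\eps\sum_{\N r\le R_0}\Big(\frac{AB}{\N r}\Big)^{1/2}\Big(T^2+\frac A{\N r}\Big)^{1/2}
 \ll(AB)^\eps\big((ABR_0)^{1/2}T+AB^{1/2}\big).
\]
For $\N r>R_0$, put $k=(a,b)$. Since $a$ is squarefree, \eqref{eq:local} shows that $G_2(a,b)=0$ unless $k^2\mid b$. These terms contribute
\[
 \ll A^\eps\sum_{\N k>R_0}(\N k)^{1/2}\frac A{\N k}\frac B{(\N k)^2}\ll A^\eps AB\,R_0^{-3/2}.
\]
The choice of $R_0$ proves the centered case.

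For general $f$, put $\Sigma_a(f,B)=B^{-5/6}\sum_bg(ab)f(b/\sqrt B)$ and
\[
 f^\circ(z)=f(z)-2^{-5/6}f(z/\sqrt2).
\]
This is a centered profile of frequency $T$, and
\[
 \Sigma_a(f,B)-\Sigma_a(f,2B)=\Sigma_a(f^\circ,B).
\]
Apply the centered case at the scales $2^kB$, $k\ge0$. The bounds sum geometrically, since $5/8<5/6$. This proves the proposition with $B^{5/6}\lim_k\Sigma_a(f,2^kB)$ in place of the stated main term.

To identify the limit, fix $a$ and $f$, and choose a radial profile $f_0$ with $\II(f_0)=1$. The fixed function $f-\II(f)f_0$ is centered, so $\Sigma_a(f-\II(f)f_0,B)\to0$. The limit is now given by \eqref{eq:limit}.
\end{proof}

\section{M\"obius-twisted sums and amplification}\label{sec:sextic}

\begin{proposition}\label{prop:sextic}
Let $X$ be large, let $r$ be squarefree of norm $R$, and let $f$ be a profile of frequency $T$. Then
\begin{equation}\label{eq:sextic}
 \sum_{c\equiv0\ (r)}\mu(c)g(c)f(c/\sqrt X)
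 \ll_\eps X^\eps\big(X^{15/32}T+X^{21/32}R^{-1/2}+X^{13/16}R^{-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:mobius}, divide into classes modulo $72$, and conjugate. It suffices to bound $S_r(1)$, where $S_r=S_{1,r}$ is formed with $Y=X$ and a profile of frequency $\asymp T$. The sum is empty unless $R\ll X$.

Put $P=X^{1/16}$. There are $\gg P/\log P$ primes $p\nmid r$ with $P/2<\N p\le P$. By Proposition \ref{prop:gram} with $M=P^6$, one of them satisfies
\[
 \begin{split}
 |S_r(p^6)|^2&\ll\frac{X^{1+\eps}}P\Big(T^2+\frac{P^6}R\Big)\Big(1+\frac{X^{1/3}}{T^2PR}\Big)\\
 &\ll X^\eps\big(X^{15/16}T^2+X^{21/16}R^{-1}+X^{19/12}R^{-2}\big).
 \end{split}
\]
For $p\nmid c$ we have $G_1(p^6,c)=G_1(1,c)$. Therefore
\[
 S_r(1)=S_r(p^6)-S_{rp}(p^6)+S_{rp}(1).
\]
By \eqref{eq:local}, every nonzero term of $S_{rp}(p^6)$ has $p^6\mid c$, and each is $O(P^3)$. Hence
\[
 S_{rp}(p^6)\ll\frac X{RP^3}=X^{13/16}R^{-1}.
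\]
Thus $S_r(1)-S_{rp}(1)$ is bounded by the right side of \eqref{eq:sextic}.

Repeat the argument with $rp$ in place of $r$. The bound does not increase, and each step multiplies the norm of the level by at least $P/2$. After $O(1)$ steps the remaining sum is empty.
\end{proof}

\section{Boundary layers}\label{sec:layers}

A \emph{layer of order $H\ge1$} is a smooth function $L$, supported in a fixed annulus, with the following two properties. Its derivatives of order $k$ are $O_k(H^k)$. On its support, one of $\log|z|$ and $\arg z$ stays within $O(1/H)$ of a constant.

We need a P\'olya--Vinogradov inequality for weights of small support.

\begin{lemma}\label{lem:pv}
Let $F$ be smooth, with support in a fixed disc and of area $O(1/H)$. Suppose that its derivatives of order $k\le2$ are $O(H^k)$. If $\psi$ is a primitive nonprincipal character of $(\OO/q)^\times$ and $A>0$, then
\[
 \sum_{x\in\OO}\psi(x)F(x/\sqrt A)\ll H^{1/2}(\sqrt A+|q|).
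\]
\end{lemma}

\begin{proof}
Put $\lambda=\sqrt A/|q|$. Poisson summation bounds the sum by
\[
 \frac A{|q|}\sum_{0\ne w\in\mathcal L}|\widehat F(w)|,
\]
up to a constant. Here $\mathcal L$ is a rotated copy of $\OO$, scaled by a factor $\asymp\lambda$.

Let $F_1=F-H^{-2}\nabla^2F$. Then $\|F_1\|_2^2\ll1/H$ and $|\widehat F_1(w)|\asymp(1+|w|^2/H^2)|\widehat F(w)|$. Periodize $F_1$ with respect to the dual lattice. That lattice has covolume $\asymp\lambda^{-2}$, and at most $O(1+\lambda^2)$ translates of the support overlap. Parseval's identity gives
\[
 \sum_{w\in\mathcal L}|\widehat F_1(w)|^2\ll(1+\lambda^{-2})/H .
\]
Also $\sum_{w\ne0}(1+|w|^2/H^2)^{-2}\ll H^2/\lambda^2$. Cauchy--Schwarz completes the proof.
\end{proof}

\begin{proposition}\label{prop:layer}
Let $L$ be a layer of order $H\le X^{1/4}$, let $1\le B\le X^{1/2}$, and let $|\alpha_a|,|\beta_b|\le1$. Then
\[
 \begin{split}
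 &\sum_{B\le\N b<2B}\sum_a\alpha_a\beta_b\,g(ab)L(ab/\sqrt X)\\
 &\qquad\ll_\eps X^\eps\bigg\{\frac X{(BH)^{1/2}}+\frac{X^{3/4}B^{1/4}}{H^{1/4}}+\frac{X^{1/2}B}{H^{1/4}}
    +X^{3/4}H^{1/4}+X^{1/2}B^{3/4}H^{1/4}\bigg\}.
 \end{split}
\]
\end{proposition}

\begin{proof}
Put $A=X/B$. By \eqref{eq:cubic} and Cauchy--Schwarz, the square of the sum is
\[
 \ll A\sum_{b_1,b_2}\bigg|\sum_{x\in\OO}\overline{\chi_{b_1}(x)}^2\chi_{b_2}(x)^2
       L(xb_1/\sqrt X)\overline{L(xb_2/\sqrt X)}\bigg|,
\]
where $b_1,b_2$ are squarefree with norms in $[B,2B)$. For $b_1=b_2$, the inner sum has $O(A/H+\sqrt A)=O(A/H)$ terms.

For $b_1\ne b_2$, the inner sum is empty unless the localized coordinate of $b_1/b_2$ is $O(1/H)$. This leaves $O(B/H+\sqrt B)$ choices of $b_2$ for each $b_1$. The character is induced by a primitive nonprincipal character modulo $q=b_1b_2/(b_1,b_2)^2$, and $|q|\le2B$. Remove the condition $(x,(b_1,b_2))=1$ by M\"obius inversion and apply Lemma \ref{lem:pv}. The inner sum is $O(X^\eps H^{1/2}(\sqrt A+B))$.

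The square of the original sum is therefore
\[
 \ll X^\eps\Big\{\frac{X^2}{BH}+X\big(BH^{-1/2}+B^{1/2}H^{1/2}\big)(\sqrt A+B)\Big\}.
\]
Taking square roots gives the result.
\end{proof}

\section{The count in Kummer's classes}\label{sec:proof}

Put $\delta=1/480$. Let $J$ be any arc of the circle, and let $F$ be the indicator function of $\{1/2<\N z\le1,\ \arg z\in J\}$. All estimates below are uniform in $J$.

\begin{proposition}\label{prop:sector}
For $X\ge1$,
\[
 \sum_c\Lambda(c)g(c)F(c/\sqrt X)=c_*\II(F)X^{5/6}+O_\eps(X^{5/6-\delta+\eps}).
\]
\end{proposition}

We may assume that $X$ is large. The proof occupies the next three subsections.

\subsection{Smoothing and the lower range}

Write $F(e^{s+i\theta})=u(s)v(\theta)$. Fix a nonnegative smooth function $\eta$ of integral one, supported in $[-1/10,1/10]$. For $H$ a power of two, convolve $u$ and $v$ with $H\eta(H\,\cdot\,)$ to obtain $u_H$ and $v_H$. Put $F_H=u_Hv_H$.

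Fourier inversion on $\CC^\times$ gives $F_H=\int\widetilde F_H(\xi)\,\xi\,d\xi$, where
\[
 \widetilde F_H(\xi)\ll(1+|\tau|)^{-1}(1+|\ell|)^{-1}(1+T/H)^{-3}.
\]
Consequently
\begin{equation}\label{eq:mass}
 \int|\widetilde F_H(\xi)|\,T^\vartheta d\xi\ll H^\vartheta\log^2(2H)\qquad(0\le\vartheta\le1).
\end{equation}
Moreover, the difference
\begin{equation}\label{eq:layers}
 F_{2H}-F_H=(u_{2H}-u_H)v_{2H}+u_H(v_{2H}-v_H)
\end{equation}
is a sum of at most four layers of order $H$, one for each edge of the region.

Choose a power of two $H_1\asymp X^{1/6+\delta}$. The functions $F(c/\sqrt X)$ and $F_{H_1}(c/\sqrt X)$ differ at $O(X/H_1+\sqrt X)$ lattice points. We may therefore replace $F$ by $F_{H_1}$. Likewise $\II(F_{H_1})=\II(F)+O(1/H_1)$.

Fix a smooth function $V$ on $[0,\infty)$ that equals one on $[0,1]$ and vanishes on $[2,\infty)$. Let
\begin{equation}\label{eq:cutoff}
 X^{2/3-2\delta}\le A_*\le2X^{2/3-2\delta}.
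\end{equation}
Insert $\Lambda(c)=-\sum_{ab=c}\mu(a)\log\N a$. Write the smoothed sum as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ carries the weight $V(\N a/A_*)$ and $\Sigma_2$ carries the weight $1-V(\N a/A_*)$.

In $\Sigma_1$, restrict to a dyadic range $\N a\asymp A$ and put $B=X/A$. For a fixed smooth cutoff $W$ equal to one on a sufficiently wide annulus,
\[
 F_{H_1}(ab/\sqrt X)=\int\widetilde F_{H_1}(\xi)\,\xi(a/\sqrt A)\,(\xi W)(b/\sqrt B)\,d\xi .
\]
Apply Proposition \ref{prop:cubic} to $\xi W$. The main terms recombine to $c_*\mathfrak d\rho(a)(\N a)^{-1}X^{5/6}\II(F_{H_1})$. By \eqref{eq:mass}, the total error is
\[
 \ll X^\eps\big(X^{1/2}A_*^{1/2}+X^{5/8}H_1^{3/4}\big)\ll X^{5/6-\delta+\eps}.
\]
Thus
\begin{equation}\label{eq:sigma1}
 \Sigma_1=c_*\mathfrak d\,\mathfrak m(A_*)\II(F)X^{5/6}+O(X^{5/6-\delta+\eps}),
\end{equation}
where
\[
 \mathfrak m(A)=-\sum_a\frac{\mu(a)\rho(a)\log\N a}{\N a}V(\N a/A).
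\]

\subsection{The upper range}

Divide $\Sigma_2$ into dyadic ranges $B\le\N b<2B$, so that $B\ll X^{1/3+2\delta}$. Let $H_0$ be the largest power of two not exceeding $\min\{H_1,X^{1/3+14\delta}/B\}$. Decompose
\[
 F_{H_1}=F_{H_0}+\sum_{H_0\le H<H_1}(F_{2H}-F_H).
\]

For the first term, use $\mu(a)g(ab)=\mu(b)\mu(c)g(c)$ with $c=ab$. For fixed $b$, the remaining weight is
\[
 \log\Big(\frac{X\N z}{\N b}\Big)\Big(1-V\Big(\frac{X\N z}{A_*\N b}\Big)\Big),\qquad z=c/\sqrt X .
\]
Each of its derivatives is $O(\log X)$ on a fixed annulus. Expand $F_{H_0}$ in characters and apply Proposition \ref{prop:sextic} with $r=b$. By \eqref{eq:mass}, the sum over $b$ is
\[
 \ll X^\eps\big(X^{15/32}BH_0+X^{21/32}B^{1/2}+X^{13/16}\big).
\]
The three exponents are at most
\[
 \frac{77}{96}+14\delta,\qquad\frac{79}{96}+\delta,\qquad\frac{78}{96}.
\]
None exceeds $5/6-\delta$, because $15\delta=3/96$.

The other terms occur only when $H_0<H_1$. In that case $BH\gg X^{1/3+14\delta}$ and $H\ll X^{1/6+\delta}$. Apply Proposition \ref{prop:layer} to the layers in \eqref{eq:layers}, absorbing the weight on $a$ into $\alpha_a$ at the cost of a logarithm. Its five terms have exponents at most
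\[
 \frac56-7\delta,\qquad\frac56-\frac{5\delta}2,\qquad\frac56-\delta,\qquad
 \frac{19}{24}+\frac\delta4,\qquad\frac{19}{24}+\frac{7\delta}4 .
\]
Summing over $B$ and $H$ gives
\begin{equation}\label{eq:sigma2}
 \Sigma_2\ll X^{5/6-\delta+\eps}.
\end{equation}

\subsection{The constant}

The sum $\Sigma_1+\Sigma_2$ does not depend on $A_*$. Take $J$ to be the whole circle, and compare \eqref{eq:sigma1} and \eqref{eq:sigma2} for two cutoffs in the range \eqref{eq:cutoff}. We find
\[
 \mathfrak m(A')-\mathfrak m(A)\ll X^{-\delta+\eps}\qquad(A=X^{2/3-2\delta}\le A'\le2A).
\]
This holds for all large $X$. Summing dyadically shows that $\mathfrak m(A)$ has a limit $\mathfrak m_\infty$, and that $\mathfrak m(A_*)=\mathfrak m_\infty+O(X^{-\delta+\eps})$.

To compute the limit, put $Z(s)=\sum_a\mu(a)\rho(a)(\N a)^{-1-s}$. For $s>0$,
\[
 s\int_0^\infty\mathfrak m(A)A^{-s-1}dA=Z'(s)\cdot s\int_0^\infty V(y)y^{s-1}dy .
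\]
The Euler product for $Z(s)\zeta^*(1+s)$ converges absolutely near $s=0$. Its value there is
\[
 \prod_p\frac{1-(\N p+1)^{-1}}{1-\N p^{-1}}=\zeta^*(2).
\]
Letting $s\to0^+$ gives $\mathfrak m_\infty=Z'(0)=1/\mathfrak d$. Together with \eqref{eq:sigma1} and \eqref{eq:sigma2}, this proves Proposition \ref{prop:sector}. \qed

\subsection{From sectors to classes}

\begin{proof}[Proof of Theorem \ref{thm:bv}]
The function $g$ vanishes on higher prime powers, and the even prime contributes $O(1)$. Sum Proposition \ref{prop:sector} over the scales $X/2^k$ and remove the logarithm by partial summation. Uniformly in $J$,
\[
 \sum_{\substack{\N\varpi\le X\\ \arg\varpi\in J}}g(\varpi)
 =c_*\frac{|J|}{2\pi}\li(X^{5/6})+O(X^{5/6-1/500}).
\]
Partial summation in the angle gives, for any $k$ of bounded variation on the circle,
\begin{equation}\label{eq:koksma}
 \sum_{\N\varpi\le X}g(\varpi)k(\arg\varpi)
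 =\frac{c_*}{2\pi}\li(X^{5/6})\int_0^{2\pi}k(\theta)\,d\theta+O\big(\|k\|X^{5/6-1/500}\big).
\end{equation}

By \eqref{eq:three}, we have $h=h_++h_-$, where
\[
 h_\pm(\theta)=\frac13\sum_{\ell=0}^2\omega^{\mp\ell}h(\theta+2\pi\ell/3).
\]
The function $e^{\mp i\theta}h_\pm(\theta)$ has period $2\pi/3$. It can therefore be written as $k_\pm(3\theta+\pi)$, with
\[
 \|k_\pm\|\ll\|h\|,\qquad\int_0^{2\pi}k_\pm(\theta)\,d\theta=\int_0^{2\pi}e^{\mp i\theta}h(\theta)\,d\theta .
\]
By \eqref{eq:cubic}, $3\theta_\varpi+\pi\equiv\arg\varpi\pmod{2\pi}$. Hence $h_\pm(\theta_\varpi)=g(\varpi)^{\pm1}k_\pm(\arg\varpi)$. Apply \eqref{eq:koksma} to $k_+$ and to $\overline{k_-}$, conjugate the second formula, and add.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kummer}]
Put
\[
 C_1=[-\tfrac\pi3,\tfrac\pi3),\qquad
 C_2=[-\tfrac{2\pi}3,-\tfrac\pi3)\cup[\tfrac\pi3,\tfrac{2\pi}3),\qquad
 C_3=[\tfrac{2\pi}3,\tfrac{4\pi}3).
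\]
Each $h_j=1_{C_j}-1/3$ satisfies \eqref{eq:three}, and $\int_0^{2\pi}h_j(\theta)\cos\theta\,d\theta=(2-j)\sqrt3$.

A rational prime congruent to $1$ modulo $3$ has two primary prime factors $\varpi$. They are not real, so their angles $\theta_\varpi$ are not multiples of $\pi/3$. Both angles lie in $C_j$ precisely when the rational prime has class $j$. Inert primes contribute $O(\sqrt X)$. Therefore
\[
 \sum_{\N\varpi\le X}h_j(\theta_\varpi)=2\Big(\KK_j(X)-\frac{\pi(X;3,1)}3\Big)+O(\sqrt X).
\]
Theorem \ref{thm:bv} now gives the result, since $\sqrt3\,c_*/(2\pi)=\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEW} B. C. Berndt, R. J. Evans and K. S. Williams, \emph{Gauss and Jacobi Sums}, Wiley, 1998.

\bibitem{DDH} A. de Faveri, A. Dunn and J. Hoffstein, Non-orthogonality of the cubic and quartic large sieves via Rankin--Selberg, arXiv:2607.07911.

\bibitem{DR} A. Dunn and M. Radziwi\l\l, Bias in cubic Gauss sums: Patterson's conjecture, \emph{Ann. of Math.} 200 (2024). Numbering follows arXiv:2109.07463v3.

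\bibitem{HB} D. R. Heath-Brown, Kummer's conjecture for cubic Gauss sums, \emph{Israel J. Math.} 120 (2000), 97--124.

\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, The distribution of Kummer sums at prime arguments, \emph{J. reine angew. Math.} 310 (1979), 111--130.

\bibitem{He} E. Hecke, \emph{Lectures on the Theory of Algebraic Numbers}, Springer, 1981.

\bibitem{Iw} H. Iwaniec, \emph{Spectral Methods of Automorphic Forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{Kub} T. Kubota, Ein arithmetischer Satz \"uber eine Matrizengruppe, \emph{J. reine angew. Math.} 222 (1966), 55--57.

\bibitem{Kum} E. E. Kummer, De residuis cubicis disquisitiones nonnullae analyticae, \emph{J. reine angew. Math.} 32 (1846), 341--359.

\bibitem{Neu} J. Neukirch, \emph{Algebraic Number Theory}, Springer, 1999.

\bibitem{NG} J. von Neumann and H. H. Goldstine, A numerical study of a conjecture of Kummer, \emph{Math. Tables Aids Comput.} 7 (1953), 133--134.

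\bibitem{O1} OpenAI, An unconditional first moment for cubic Gauss sums, preprint, 25 September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$, preprint, 30 September 2026, and the alternate $11/12$ proof, 5 October 2026, github.com/openai/math.

\bibitem{P1} S. J. Patterson, A cubic analogue of the theta series, \emph{J. reine angew. Math.} 296 (1977), 125--161.

\bibitem{P2} S. J. Patterson, On the distribution of Kummer sums, \emph{J. reine angew. Math.} 303/304 (1978), 126--143.

\bibitem{XS} Y. Xu and H. Sang, A matching lower bound for the sextic large sieve and structured prime moments, arXiv:2610.17675.

\end{thebibliography}

\end{document}
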